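\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\bb}{\mathbb}
\newcommand{\roi}{\mathcal O}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fS}{\mathfrak S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\Fbar}{\overline{\bb F}_p}
\newcommand{\ep}{\varepsilon}
\newcommand{\et}{\text{\rm\'et}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Fr}{\mathrm{Fr}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spf}{Spf}
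\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Integral $p$-adic Hodge theory\\ with arbitrary mod $p$ coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Let $k$ be an algebraically closed field of characteristic $p>0$, let $K$ be an extension of $W(k)[\frac1p]$ of finite degree $e$, and let $C$ be a completed algebraic closure of $K$. Let $\fX$ be a smooth projective $\roi_K$-scheme with connected fibres of dimension $d\ge1$, and put $X:=\fX_C$ and $Y:=\fX_k$. We fix a polarisation of $Y$, a uniformiser $\pi$ of $K$, and a compatible system $\pi^\flat$ of $p$-power roots of $\pi$. A \emph{representation} is a continuous homomorphism $\rho:\pi_1(X)\to\GL_n(\Fbar)$, with $\Fbar\subseteq k$ discrete. A \emph{connection} is a coherent $\roi_Y$-module with an integrable connection. A torsion-free connection of degree zero is \emph{semistable} if it has no horizontal subsheaf of positive degree.

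Bhatt, Morrow and Scholze \cite{BMS} showed that the special fibre controls the $p$-torsion in the cohomology of the generic fibre. In particular,
\[\dim H^i_\et(X,\bb F_p)\le\dim H^i_\dR(Y).\]
A general representation is wildly ramified along $Y$ and comes with no integral structure, so it is not clear what should stand on the right when $\bb F_p$ is replaced by $\rho$. We show that every representation nevertheless has a special fibre. No condition is imposed on $\rho$, $p$, $e$ or $d$.

\begin{theorem}\label{thm:main}
Let $\rho$ be a representation of rank $n$. The prismatic crystal of $\rho$ contains a lattice whose special fibre is a torsion-free connection $\cE$ of rank $n$ with the following properties.
\begin{itemize}
\item[(i)] $\cE$ is semistable, its $p$-curvature is nilpotent, and its Chern classes vanish in $CH^*(Y)_{\bb Q}$. The direct sum $\spe(\rho)$ of the reflexive hulls of its Jordan--H\"older factors does not depend on the lattice.
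\item[(ii)] $\dim H^i_\et(X,\rho)\le\dim H^i_\dR(Y,\cE)$ for all $i$.
\item[(iii)] If $\rho$ is semisimple, then it factors through the specialisation map $\pi_1(X)\to\pi_1(Y)$ if and only if the $\roi_Y$-module underlying $\spe(\rho)$ is strongly semistable.
\end{itemize}
\end{theorem}

Crystals and lattices are defined in Section 2. The second result says that, over $\roi_C$, every mod $p$ local system of rank $n$ has a Frobenius structure like that of a crystalline one whose weights lie in an interval of length about $n-1$. Below, $\xi^a$ stands for an element of $\roi_C^\flat$ whose valuation is $ae$ times that of $\pi^\flat$.

\begin{theorem}\label{thm:height}
Let $q$ be a power of $p$, let $\bb L$ be an $\bb F_q$-local system of rank $n$ on $X$, and let $\epsilon>0$ be rational. Then the prismatic crystal of $\bb L$ contains an $\bb F_q$-stable lattice $M$ with semistable special fibre such that
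\[\xi^{\,n-1+\epsilon}M\subseteq\phi^*M\subseteq M.\]
\end{theorem}

This bound involves neither $q$ nor $\fX$. It therefore leads to a non-abelian version of the ramification bounds of J.-M.~Fontaine \cite{Fo}. Write $G_K^w$ for the ramification subgroups of $G_K$ in the upper numbering.

\begin{theorem}\label{thm:ram}
For each $n$ there is a number $w=w(K,n)$ with the following property. Let $U$ be the geometric generic fibre of any $\fX$ as above, or of the complement of a finite \'etale divisor in any such $\fX$ with $d=1$. Then $G_K^w$ fixes the isomorphism class of every continuous representation $\pi_1(U)\to\GL_n(\Fbar)$.
\end{theorem}

Earlier integral results with coefficients concern special local systems. For crystalline ones, integral structures and comparison theorems are due to G.~Faltings \cite{Fa} in the Fontaine--Laffaille range and to H.~Guo and E.~Reinecke \cite{GR} in general. G.~Lan, M.~Sheng and K.~Zuo \cite{LSZ} work in the direction opposite to ours: for $e=1$ and small rank they attach crystalline representations to periodic semistable Higgs bundles (see also A.~Langer \cite{La2}). H.~Esnault and M.~Groechenig \cite{EG} treat rigid local systems at large primes. For an arbitrary local system, Bhatt and Scholze \cite{BS2} provide a crystal in which $\xi$ has been inverted. This is our starting point, but it has no special fibre. Part (iii) of Theorem \ref{thm:main} rests on, and complements, the description of the representations of $\pi_1(Y)$ by H.~Lange and U.~Stuhler \cite{LS}.

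To illustrate Theorem \ref{thm:ram}, consider a Galois cover of $\bb P^1_{\overline{\bb Q}}$ branched over $0,1,\infty$, with group $G$. Its field of moduli is unramified at $p$ if $p\nmid|G|$, by S.~Beckmann \cite{Be}, and tamely ramified if $p^2\nmid|G|$, by S.~Wewers \cite{We}. A.~Obus \cite{Ob} has bounds for certain groups with cyclic Sylow $p$-subgroups. Theorem \ref{thm:ram} shows that if $G\subseteq\GL_n(\Fbar)$, then the ramification breaks at $p$ of the field of moduli of the cover (without its $G$-action) are bounded in terms of $p$ and $n$. So a single bound serves for all finite simple groups of Lie type of a given rank in characteristic $p$, however large their Sylow subgroups.

We keep the good reduction hypothesis of \cite{BMS} throughout. We do not show that $\cE$ can be chosen locally free when $d\ge2$, and we do not determine the image of $\spe$.

\section{Strategy of the proof}
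Let $\fS=W(k)[[u]]$ be the Breuil--Kisin prism, with $\phi(u)=u^p$ and with ideal generated by the monic minimal polynomial $E$ of $\pi$. Map it to $\bb A_{\inf}$ by $u\mapsto[\pi^\flat]$. This embeds $F:=k((u))$ in $C^\flat$, and we normalise the valuation by $v(u)=1$. The letter $\Lambda=k[[t]]$ denotes the ring of integers of a finite, possibly inseparable, extension of $F$ in $C^\flat$. We enlarge it whenever needed. For $a\in\bb Q$ we write $u^a$ for an element of valuation $a$.

Cover the $p$-adic completion of $\fX$ by finitely many non-empty affines $\Spf R_a$, each \'etale over a torus with coordinates $T_1,\dots,T_d$. Lift $R_a$ to a formally smooth $\fS$-algebra $\widetilde R_a$ with $\phi(T_i)=T_i^p$. Then $\prod_a\widetilde R_a$ covers the final object of the prismatic site of $\fX$ over $\fS$. The terms of its \v Cech nerve are prismatic envelopes. They are completely flat over each factor, and their formation commutes with change of the base prism \cite[Prop.~3.13]{BS1}.

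Let $B^\bullet$ be the base change of this nerve along $\fS\to\Lambda$. Thus $B:=B^0=\prod_aB_a$, where $B_a=R_{a,k}[[t]]$ is regular. Each $B^j$ is $t$-adically complete, and hence flat over the noetherian ring $B$. The map $\phi$ is the absolute Frobenius.

A \emph{crystal} is a finitely generated $B$-module $M$ with a descent datum for $B^\bullet$. We write the descent datum as a coaction $\ep:M\to M\otimes_{B,p_1}B^1$, semilinear for $p_2$. Crystals form an abelian category on which $\phi^*$ is exact. We let $R\Gamma(M)$ be the complex $M\otimes_BB^\bullet$. If $M$ has no $t$-torsion, then the terms of this complex are $t$-adically complete, so such crystals and the maps between them may be constructed modulo powers of $t$. A \emph{Laurent crystal} is a finite projective $B[\frac1t]$-module with a descent datum. In \S\ref{ss:crystals} we establish the following.

\begin{itemize}
\item[(C1)] Crystals killed by $t$ are equivalent to connections with nilpotent $p$-curvature. For any crystal $M$, let $\cE(M)$ be the connection corresponding to $M/t$. Then $\dim H^i(M/t)=\dim H^i_\dR(Y,\cE(M))$. Moreover $\cE(\phi^*M)$ is the absolute Frobenius pullback $\Fr^*\cE(M)$ with its canonical connection.
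\item[(C2)] Every Laurent crystal $\cM$ contains a \emph{lattice}, meaning a crystal $M\subseteq\cM$ with $M[\frac1t]=\cM$ whose \emph{special fibre} $\cE(M)$ is torsion-free. For any lattice, $R\Gamma(M)$ is a perfect complex over $\Lambda$ with derived reduction $R\Gamma(M/t)$.
\item[(C3)] For $\Lambda$ large enough, a representation $\rho$ of rank $n$ determines a Laurent crystal $\cM_\rho$ of rank $n$, compatibly with sums, tensor products and duals. One has $\phi^*\cM_\rho\cong\cM_{\rho^{(p)}}$, where $\rho^{(p)}$ is obtained by raising matrix entries to the $p$-th power. Finally $\dim H^i_\et(X,\rho)\le\dim H^i(\cM_\rho)$, with equality for $i=0$.
\end{itemize}

If $\rho$ takes values in $\GL_n(\bb F_q)$ with $q=p^f$, then $\phi^{f*}\cM_\rho\cong\cM_\rho$. This periodicity makes $\cM_\rho$ behave like the semistable generic fibre of a family over $\Lambda$, and Langton's method applies. Call a lattice \emph{semistable} if its special fibre is. We prove the following in \S\ref{ss:langton}.

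\begin{proposition}\label{prop:langton}
$\cM_\rho$ contains a semistable lattice.
\end{proposition}

Different lattices are compared by an elementary lemma.

\begin{lemma}\label{lem:compare}
Let $M,M'$ be crystals without $t$-torsion such that $M[\frac1t]=M'[\frac1t]$. For $c\in\bb Z$, let $\cF^c\subseteq\cE(M)$ and $\cG_c\subseteq\cE(M')$ correspond to the images of $M\cap t^cM'$ and $t^{-c}M\cap M'$. These are finite horizontal filtrations, and $\cF^c/\cF^{c+1}\cong\cG_c/\cG_{c-1}$. In particular $\ch\cE(M)=\ch\cE(M')$, and $\deg\cF^{c+1}+\deg\cG_c=\deg\cE(M)$.
\end{lemma}
\begin{proof}
Both quotients correspond to $(M\cap t^cM')/\bigl((tM\cap t^cM')+(M\cap t^{c+1}M')\bigr)$.
\end{proof}

Applied to a lattice $M\subseteq\cM_\rho$ and to $\phi^{f*}M$, the lemma gives $\ch_i\cE(M)=q^i\ch_i\cE(M)$. So the special fibre of every lattice in $\cM_\rho$ has vanishing rational Chern classes.

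\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $M\subseteq\cM_\rho$ be a semistable lattice and $\cE=\cE(M)$. Part (ii) follows from (C1)--(C3) by semicontinuity for the perfect complex $R\Gamma(M)$.

If $M'$ is another semistable lattice, then $\deg\cF^{c+1}$ and $\deg\cG_c$ are non-positive with sum zero, so both vanish. Away from codimension two, the two filtrations therefore have semistable graded pieces of degree zero, and these pieces are isomorphic. This proves (i).

For (iii), suppose first that $\rho$ comes from an $\bb F_q$-local system $\bb L_0$ on $Y$, equivalently on $\fX$. Tensoring $\bb L_0$ over $\bb F_q$ with the structure sheaf gives a lattice $M_0$ with
\[\phi^{f*}M_0\cong M_0,\qquad \cE(M_0)=\Fr^*(\bb L_0\otimes_{\bb F_q}\roi_Y).\]
This bundle becomes trivial on a finite \'etale cover. So it is strongly semistable, and so is $\spe(\rho)$.

For the converse we may assume that $\rho$ is irreducible, since $\spe$ is additive. Let $\cF\subseteq\cE(M)$ be saturated and horizontal of degree zero, corresponding to $M_1/tM$. Over $\Lambda'=\Lambda[t^{1/p}]$, the lattice $M_1\otimes\Lambda'+t^{1/p}M\otimes\Lambda'$ has special fibre $\cF\oplus\cE(M)/\cF$. By repeating this we may assume that $\cE(M)$ is a direct sum of stable connections. Its reflexive hull is then $\cG:=\spe(\rho)$.

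Suppose that $\cG$ is strongly semistable. Then $\phi^{f*}M$ is also a semistable lattice in $\cM_\rho$. By (i), its special fibre has as many Jordan--H\"older factors as $\cE(M)$ has summands. So $\Fr^{f*}$ of each summand is a stable connection, and $\Fr^{f*}\cG\cong\cG$ as connections. The Fitting ideals of $\cG$ equal their own Frobenius powers, so $\cG$ is locally free. By \cite{LS}, a bundle isomorphic to its pullback under $\Fr^f$ comes from an $\bb F_q$-local system. Applying this to $\Fr^{(f-1)*}\cG$, we get $\cG\cong\cE(M_0)$, where $M_0$ is as above and belongs to a representation $\rho_0$ of $\pi_1(Y)$. The subsheaf $\cE(M)\subseteq\cG$ has the same Chern character as $\cG$, so it equals $\cG$. Hence $M_0/t\cong M/t$, and pulling back gives
\[M_0/t^{q^m}\cong(\phi^{mf*}M)/t^{q^m}\qquad(m\ge0).\]

Some multiple of the lattice $\phi^{mf*}M$ lies in $M$ but not in $tM$. So for every $m$ there is a map $M_0\to M/t^{q^m}$ which is non-zero modulo $t$. The modules $\Hom(M_0,M/t^j)$ have finite length by (C1), so the Mittag-Leffler argument yields a non-zero map $M_0\to M$. By (C3) for $\rho_0^\vee\otimes\rho$ there is a non-zero map $\rho_0\to\rho$. Thus $\rho$ is a quotient of $\rho_0$.
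\end{proof}

\begin{remark}
Let $\bb L$ be any $\bb Z_p$-local system on $X$, and let $\cE$ be attached to $\bb L/p$. If $\dim H^i_\dR(Y,\cE)$ equals the rank of $H^i_\et(X,\bb L)$, then (ii) and the universal coefficient sequence show that $H^i_\et(X,\bb L)$ and $H^{i+1}_\et(X,\bb L)$ are torsion-free.
\end{remark}

\begin{remark}
If $\mu_{\max}(\Omega^1_Y)\le0$, then the kernel of $\pi_1(X)\to\pi_1(Y)$ is a pro-$p$ group. Indeed, in this case semistable sheaves on $Y$ are strongly semistable \cite{MR}, and their tensor products are semistable \cite{La1}. So the maximal destabilising subsheaf of a connection has vanishing second fundamental form. Every $\spe(\rho)$ is therefore strongly semistable. By (iii), the kernel acts unipotently in every representation.
\end{remark}

\section{Construction of the lattices}

\subsection{Crystals modulo $p$}\label{ss:crystals}

\begin{proof}[Proof of (C1)]
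This is the mod $p$ crystalline comparison with coefficients, a form of the Cartier transform \cite{OV}. We recall the argument. Put $V=\coprod_a\Spec R_{a,k}$. The ring $B^j/t$ is the reduction modulo $p$ of the prismatic envelope, over $W(k)$, of $V\times_Y\dots\times_YV\subseteq V^{j+1}$. By \cite[Cor.~2.39]{BS1}, its pullback along the Frobenius of $V^{j+1}$ is the divided power envelope $D^j$. In other words, $\Spec D^\bullet$ is the restriction of the flat groupoid $\Spec B^\bullet/t$ along the faithfully flat map $\Fr:V\to V$. By descent, the two groupoids have the same quasi-coherent modules and the same cohomology.

Descent data for $D^\bullet$ are connections with nilpotent $p$-curvature, and their cohomology is de Rham cohomology \cite[Thms.~6.6, 7.1]{BO}. All of these maps commute with the absolute Frobenius. Note that $\cE(M)|_V=\Fr^*(M/t)$, so $\cE(M)$ is torsion-free exactly when $M/t$ is.
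\end{proof}

The next lemma adapts an argument of J.-P.~Serre for comodules \cite{Se2}.

\begin{lemma}\label{lem:serre}
Let $\cM$ be a Laurent crystal and $S\subseteq\cM$ a finitely generated $B$-submodule with $S[\frac1t]=\cM$. Then $S^\circ:=\ep^{-1}(S\otimes_BB^1)$ is a crystal, and $t^cS\subseteq S^\circ\subseteq S$ for some $c$.
\end{lemma}
\begin{proof}
The counit gives $S^\circ\subseteq S$. Clearing denominators in the coaction on generators of $S$ gives $t^cS\subseteq S^\circ$.

By definition $\ep$ embeds $\cM/S^\circ$ in $(\cM/S)\otimes_BB^1$. By flatness, $\ep\otimes1$ embeds $(\cM/S^\circ)\otimes_BB^1$ in $(\cM/S)\otimes_BB^1\otimes_BB^1$. The latter equals $(\cM/S)\otimes_BB^2$, because $\cM/S$ is $t$-power torsion. For $m\in S^\circ$, coassociativity shows that $(\ep\otimes1)\ep(m)$ vanishes in this module. So $\ep(m)\in S^\circ\otimes_BB^1$. The resulting map $p_2^*S^\circ\to p_1^*S^\circ$ is an isomorphism, since its inverse is obtained by exchanging the two factors.
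\end{proof}

\begin{proof}[Proof of (C2)]
Let $M\subseteq\cM$ be the reflexive hull of some $S^\circ$. It is a crystal, since duals commute with flat base change, and $M/t$ is torsion-free over $B/t$. For any lattice, $R\Gamma(M)$ is a complex of complete torsion-free $\Lambda$-modules. By (C1) its reduction has finite-dimensional total cohomology, so it is perfect.
\end{proof}

Since $R\Gamma(M)$ is perfect, the cohomology of a Laurent crystal commutes with completed base change from $\Lambda$ to $\roi_C^\flat$.

\begin{proof}[Proof of (C3)]
We use the mod $p$ case of \cite[Cors.~3.7, 3.8]{BS2}. For a bounded $p$-adic formal scheme $\mathfrak Z$, this gives a tensor equivalence $\bb L\mapsto\cM(\bb L)$ from $\bb F_p$-local systems on the generic fibre to crystals in vector bundles over $(\roi_\Delta/p)[1/I]$ on the absolute prismatic site, equipped with an isomorphism $\phi^*\cM\cong\cM$. It is compatible with pullback. The \'etale cohomology of $\bb L$ is the fibre of $\phi-1$ on the cohomology of $\cM(\bb L)$. Over a perfectoid base the absolute and relative sites agree. Since $X$ is proper, its algebraic and analytic \'etale cohomologies agree as well.

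Let $\bb L$ be an $\bb F_q$-local system on $X$ giving rise to $\rho$. We first descend $\cM(\bb L)$ to some $\Lambda$. Choose a model of $\bb L$ over a finite extension $K'\subseteq C$ of $K$, and let $\bb L'$ be its pushforward to $\fX_K$. It is a module over the pushforward of $\bb F_p$. The crystal of that pushforward comes from $\Spf\roi_K$, and its value on $\fS$ is a finite \'etale $F$-algebra $A$ with $\Hom_F(A,C^\flat)=\Hom_K(K',C)$. The inclusion $K'\subseteq C$ thus defines a quotient field $F'\subseteq C^\flat$ of $A$. Restrict $\cM(\bb L')$ to the site over $\fS$ and apply $-\otimes_AF'$. The result is a Laurent crystal over $\roi_{F'}$, with Frobenius and $\bb F_q$-action, whose base change to $\roi_C^\flat$ is $\cM(\bb L)$. Since $\Hom$ commutes with this base change, the descended crystal and its summands are unique up to isomorphism over any common $\Lambda$.

Let $\cM_\rho$ be the summand on which $\bb F_q$ acts through its inclusion in $k$. The Frobenius identifies $\phi^*\cM_\rho$ with the summand on which $x\in\bb F_q$ acts by $x^p$, and this is $\cM_{\rho^{(p)}}$. Compatibility with tensor operations is inherited from $\cM(-)$.

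By (C2), $H^i:=H^i(\cM(\bb L))$ has finite dimension over the algebraically closed field $C^\flat$. So $\phi-1$ is surjective on it, $H^i_\et(X,\bb L)=(H^i)^{\phi=1}$, and the map
\[(H^i)^{\phi=1}\otimes_{\bb F_p}C^\flat\longrightarrow H^i\]
is injective. It is bijective if $\phi$ is injective on $H^i$. This holds for $i=0$, because $B\widehat\otimes_\Lambda\roi_C^\flat$ is reduced. Taking the summand for $\bb F_q\subseteq k$ finishes the proof.
\end{proof}

\subsection{Elementary modifications}\label{ss:langton}

\begin{proof}[Proof of Proposition \ref{prop:langton}]
Let $M\subseteq\cM_\rho$ be a lattice, and let $N\subseteq M$ be a subcrystal such that $M/N$ has no $t$-torsion. We claim that
\begin{equation}\label{eq:deg}
\deg\cE(N)\le0.
\end{equation}
Using $\phi^{mf*}\cM_\rho\cong\cM_\rho$, put $N_m=M\cap(\phi^{mf*}N)[\frac1t]$. Then $\cE(N_m)$ is a subsheaf of $\cE(M)$, and by Lemma \ref{lem:compare} it has degree $q^m\deg\cE(N)$. The degrees of the subsheaves of $\cE(M)$ are bounded above, which proves \eqref{eq:deg}.

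We now follow S.~Langton \cite{Lt}. Suppose that no lattice is semistable, and start from any lattice $M_0$. Given $M_j$, let $\cF_j\subseteq\cE(M_j)$ be the maximal destabilising horizontal subsheaf and $\cG_j$ the quotient. Let $M_{j+1}\subseteq M_j$ be the preimage of $\cF_j$. There is an exact sequence
\[0\to\cG_j\to\cE(M_{j+1})\to\cF_j\to0,\]
so $M_{j+1}$ is a lattice. Non-zero horizontal subsheaves of $\cG_j$ have slope less than $\mu(\cF_j)$. Hence $\mu(\cF_{j+1})\le\mu(\cF_j)$, with equality only if $\cF_{j+1}\cap\cG_j=0$.

These slopes are positive and lie in $\frac1{n!}\bb Z$, so they become constant, and then so do the ranks. From that point on, $\cG_j\to\cG_{j+1}$ is an injection of torsion-free sheaves of equal rank and degree. The $\cG_j$ thus increase inside a fixed reflexive hull, and they stabilise.

After renumbering, multiplication by $t$ induces isomorphisms $M_j/M_{j+1}\cong M_{j+1}/M_{j+2}$ for all $j\ge0$. So $M_0/M_j$ is flat over $\Lambda/t^j$ and is the reduction of $M_0/M_{j+1}$. The limit is a quotient crystal $M_0/N$ without $t$-torsion, and $\cE(N)=\cF_0$. This contradicts \eqref{eq:deg}.
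\end{proof}

\subsection{Bounding the height}
The Hodge numbers of an irreducible variation of Hodge structure have no gaps, by Griffiths transversality. In the same way, a large gap between the elementary divisors of Frobenius will give a horizontal submodule. We descend this submodule along Frobenius and use it to improve the lattice.

Fix one chart $a$, and let $\eta$ be the prime ideal $(t)$ of $B_a$. The local ring at $\eta$ is a discrete valuation ring.

\begin{lemma}\label{lem:eta}
Let $M\subseteq\cM$ be a lattice and $N\subseteq\cM$ a crystal. If $N_\eta\subseteq M_\eta$, then $N\subseteq M$.
\end{lemma}
\begin{proof}
The part of $(N+M)/M$ killed by $t$ is a subcrystal of $t^{-1}M/M$ of generic rank zero. It vanishes because $\cE(M)$ is torsion-free.
\end{proof}

Write the $(a,a)$-component of $B^1$ as $B_a\oplus J$, using $p_1$, where $J$ is the augmentation ideal. Let $z_i\in J$ be the class of $(p_2T_i-p_1T_i)/E$. Modulo $u^e$ the maps $p_1$ and $p_2$ agree, and this component is the divided power polynomial algebra on $z_1,\dots,z_d$, with each $z_i$ primitive \cite[Prop.~5.7]{Ti}. So for any crystal $M$ there are commuting nilpotent linear operators $\theta_i$ on $M_a/u^e$ such that, on this component,
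\begin{equation}\label{eq:higgs}
\ep(m)\equiv\sum_\alpha\theta^\alpha(m)\otimes z^{[\alpha]}\pmod{u^e}.
\end{equation}

The $p$-th power map kills a divided power ideal in characteristic $p$, so $\phi(J)\subseteq u^eJ$. We need the leading term of $\phi(z_i)$. Before reduction modulo $p$ we have
\[(E^p+p\delta(E))(z_i^p+p\delta(z_i))=(T_i+Ez_i)^p-T_i^p.\]
Cancel $E^pz_i^p$, divide by $p$, and reduce modulo $p$. Writing $\lambda\in k[[u]]^\times$ for the class of $\delta(E)^{-1}$, we obtain
\begin{equation}\label{eq:zp}
z_i^p\equiv\lambda u^eT_i^{p-1}z_i\pmod{u^{2e}J}.
\end{equation}

Now let $M$ be a lattice and $L=\phi^*M$. By the above, $\ep(m)-m\otimes1\in u^eL_a\otimes J$ for all $m\in L_a$. Let $\nabla_i(m)\in L_a/u^e$ be the coefficient of $z_i$ in $u^{-e}(\ep(m)-m\otimes1)$. For $b\in B_a$ we have $p_2(b)\equiv b+u^e\sum_i\frac{\partial b}{\partial T_i}z_i$ modulo $u^{2e}$. So $\nabla_i$ defines an operator on $L_a/u^e$ satisfying the Leibniz rule for $\partial/\partial T_i$.

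\begin{lemma}\label{lem:descent}
Let $0<\gamma\le e$, and let $P\subseteq L_a/u^\gamma$ be a submodule stable under all $\nabla_i$. After extending scalars to $\Lambda^{1/p}$, we have $P=\phi^*P'$ for a submodule $P'\subseteq M_a/u^{\gamma/p}$ stable under all $\theta_i$.
\end{lemma}
\begin{proof}
Let $\partial_i$ be the components of the canonical connection on the Frobenius pullback $L_a/u^\gamma$. Put $\Theta_i=\phi^*\theta_i$; these operators commute with the $\partial_j$. Applying $\phi$ to \eqref{eq:higgs} and using \eqref{eq:zp}, we find
\[\nabla_i=\partial_i+A_i,\qquad A_i=\lambda T_i^{p-1}\Theta_i+\sum_{|\alpha|\ge2}c_{i\alpha}\Theta^\alpha,\quad c_{i\alpha}\in B_a/u^\gamma.\]
The operator $A_i$ commutes with its derivatives, and $\partial_i^p=0$. Jacobson's formula therefore gives
\[\nabla_i^p=\partial_i^{p-1}(A_i)+A_i^p=-\lambda\Theta_i+(\text{terms of degree at least two in }\Theta).\]
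The $\Theta_i$ are nilpotent, so they are polynomials in the $\nabla_j^p$ with coefficients in $B_a/u^\gamma$. Hence $P$ is stable under the $\Theta_i$, and so also under the $\partial_i$.

Frobenius identifies $(B_a\otimes_\Lambda\Lambda^{1/p})/u^{\gamma/p}$ with the subring of $B_a/u^\gamma$ killed by the $\partial_i$. By Cartier descent \cite[Thm.~5.1]{Ka}, $P$ is the pullback of a submodule $P'$. It is stable under the $\theta_i$ by faithful flatness.
\end{proof}

For lattices $L,N$ in the same Laurent crystal, choose a basis $x_1,\dots,x_n$ of $L_\eta$ such that the $u^{-a_i}x_i$ form a basis of $N_\eta$, with $a_1\le\dots\le a_n$. We call the $a_i$ the \emph{exponents} of $(L,N)$, and put $\dist(L,N)=a_n-a_1$. This function is symmetric and satisfies the triangle inequality.

\begin{proposition}\label{prop:gap}
Let $M\subseteq\cM_\rho$ and $N\subseteq\phi^*\cM_\rho$ be semistable lattices, and let $0<\gamma\le e$ be rational. Suppose that the exponents of $(\phi^*M,N)$ satisfy $a_{r+1}-a_r\ge e+\gamma$ for some $r$. Then, over a larger $\Lambda$, there is a semistable lattice $M'\subseteq\cM_\rho$ with
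\[\dist(M,M')=\gamma/p,\qquad\dist(\phi^*M',N)=\dist(\phi^*M,N)-\gamma.\]
\end{proposition}
\begin{proof}
Put $L=\phi^*M$ and $L^c=L\cap u^cN$. For $m\in L^c_a$, the element $\ep(m)-m\otimes1$ lies both in $u^eL_a\otimes J$ and in $u^cN_a\otimes J$. Since $J$ is flat, it lies in $u^eL_a^{c-e}\otimes J$. This gives the transversality relation
\[\nabla_i(L^c_a)\subseteq L_a^{c-e}\pmod{u^eL_a}.\]

Take $c=a_{r+1}$. By the hypothesis, $L^c_\eta$ and $L_\eta^{c-e}$ have the same image in $L_\eta/u^\gamma$, namely the span of $x_{r+1},\dots,x_n$. So the preimage $P\subseteq L_a/u^\gamma$ of this span is stable under the $\nabla_i$. Extend scalars and let $P'$ be as in Lemma \ref{lem:descent}.

Let $S\subseteq M$ be the preimage of $P'$ on the chart $a$, and all of $M$ on the other charts. By \eqref{eq:higgs}, and because $M$ is a crystal, the crystal $S^\circ$ of Lemma \ref{lem:serre} agrees with $S$ on the chart $a$. Let $M'$ be its reflexive hull. It is a lattice, and
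\[(\phi^*M')_\eta=\langle u^\gamma x_1,\dots,u^\gamma x_r,x_{r+1},\dots,x_n\rangle.\]
This gives both distance formulas. By Lemma \ref{lem:eta} it also gives $u^{\gamma/p}M\subseteq M'\subseteq M$ and $L^c\subseteq\phi^*M'$.

It remains to see that $M'$ is semistable. The image of $L^c$ in $\cE(L)$ has non-negative degree, by Lemma \ref{lem:compare} and the semistability of $N$. Let $\cF^\bullet$ be the filtration of $\cE(M)$ which that lemma attaches to $(M,M')$. Then $\Fr^*\cF^0$ contains the image of $L^c$ and has the same rank, so $\deg\cF^0\ge0$. Every other step of $\cF^\bullet$ is zero, or is $\cE(M)$, or contains $\cF^0$ and has the same rank. As $M$ is semistable, all the steps have degree zero. Away from codimension two, the torsion-free connection $\cE(M')$ is therefore an iterated extension of semistable connections of degree zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:height}]
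Write $\cM(\bb L)=\bigoplus_{j\in\bb Z/f}\cM_j$, where $\cM_j=\cM_{\rho^{(p^j)}}$, so that $\phi^*\cM_j=\cM_{j+1}$. Choose semistable lattices $M_j\subseteq\cM_j$ and a rational $0<\gamma\le e$ with $(n-1)\gamma\le e\epsilon$.

Suppose that the exponents of some pair $(\phi^*M_j,M_{j+1})$ have a gap of at least $e+\gamma$. Replace $M_j$ by the lattice of Proposition \ref{prop:gap}. By the triangle inequality, $\sum_j\dist(\phi^*M_j,M_{j+1})$ drops by at least $\gamma-\gamma/p$; this also holds when $f=1$. So after finitely many steps no such gap remains, and each distance is at most $(n-1)(e+\gamma)$.

Multiplying each $M_j$ by $u^{b_j}$ adds $pb_j-b_{j+1}$ to the exponents of the $j$-th pair. This linear map of $\bb Q^f$ is invertible, so we may arrange that $a_1=0$ for every pair. By Lemma \ref{lem:eta}, $M=\bigoplus_jM_j$ has the required properties.
\end{proof}

\subsection{The final step: ramification}
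We join $\bb L$ to a Galois conjugate by a family of local systems over a disc. The use of discs to measure ramification is in the spirit of \cite{AS}. The next lemma is the standard approximation argument for Frobenius modules of finite height, cf.~\cite{CL}.

\begin{lemma}\label{lem:lift}
Let $A$ be a $u$-adically complete $k[[u]]$-algebra without $u$-torsion, and let $h>0$ be an integer. Let $M,M'$ be finite projective $A$-modules with injective maps $\Phi:\phi^*M\to M$ and $\Phi':\phi^*M'\to M'$ whose cokernels are killed by $u^h$. Then every Frobenius-equivariant map $M/u^{3h}\to M'/u^{3h}$ is congruent modulo $u^{2h}$ to a unique Frobenius-equivariant map $M\to M'$.
\end{lemma}
\begin{proof}
The additive operator $\sigma(\alpha)=\Phi'\circ\phi^*\alpha\circ\Phi^{-1}$ sends $u^c\Hom(M,M')$ into $u^{pc-h}\Hom(M,M')$. So it is a contraction of $u^{2h}\Hom(M,M')$, which gives uniqueness. If $\alpha$ is any lift of the given map, then $\sigma(\alpha)-\alpha$ is divisible by $u^{2h}$, and $\lim\sigma^m(\alpha)$ is the required map.
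\end{proof}

Let $K_\infty=K(\pi^{1/p^\infty})$. Its absolute Galois group acts on $\bb A_{\inf}$ fixing $\fS$, and is thereby identified with $G_F$.

\begin{proposition}\label{prop:disc}
Suppose that $d=1$, and let $\bb L$ be an $\bb F_q$-local system of rank $n$ on $X$. Then $g^*\bb L\cong\bb L$ for all $g\in G_F^{3ne}$.
\end{proposition}
\begin{proof}
Put $h=ne$, and let $M=\bigoplus_jM_j$ be given by Theorem \ref{thm:height} with $\epsilon=1$. Since $Y$ is a curve, $M$ is projective over $B$. We may assume that $\Lambda=k[[y^{1/p^m}]]$, where $F'=k((y))$ is a finite Galois extension of $F$.

Put $\beta=g(y)-y$ and $D=\roi_C^\flat\langle s^{1/p^\infty}\rangle$. Since $D$ is perfect, there is a continuous $k$-algebra map $\tau:\Lambda\to D$ with $\tau(y)=y+\beta s$. It is the inclusion at $s=0$, and it is $g$ at $s=1$. Let $Q$ be the minimal polynomial of $y$ over $F$. Since $\roi_{F'}=k[[u,y]]/(Q)$, the element $\tau(u)-u$ is divisible by $Q(y+\beta s)$. The valuation of the latter is at least
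\[\sum_{\sigma\in\Gal(F'/F)}\min\{v(\sigma y-y),v(\beta)\}\ \ge\ 3h+1,\]
by the formula for the Herbrand function \cite[IV, \S3, Lem.~3]{Se1}. So $\tau$ induces a map of $k[[u]]$-algebras $\Lambda\to D/u^{3h}$.

Let $B_D^\bullet$ be the completed base change of our \v Cech nerve along $\fS\to\roi_C^\flat\to D$. Its terms are $u$-adically complete and have no $u$-torsion. Pulling $M$ back along $\tau$ gives a projective $B_D^0/u^{3h}$-module with descent datum, Frobenius and $\bb F_q$-action. Lift its summands to projective $B^0_D$-modules $\widetilde M_j$, and lift the Frobenius to maps $\phi^*\widetilde M_j\to\widetilde M_{j+1}$. Their cokernels are still killed by $u^h$, by Nakayama's lemma, and they are injective because the ranks agree.

By Lemma \ref{lem:lift} over $B_D^1$, the descent datum modulo $u^{2h}$ lifts to a Frobenius-equivariant isomorphism. Uniqueness shows that this lift is $\bb F_q$-linear and satisfies the cocycle condition over $B^2_D$. After inverting $u$ we obtain a Laurent crystal with Frobenius on the base change of $\fX$ to the untilt $\roi_C\langle s^{1/p^\infty}\rangle$. By \cite{BS2}, it defines an $\bb F_q$-local system $\widetilde{\bb L}$ on the product of $X$ with a perfectoid disc. By Lemma \ref{lem:lift} again, its fibres at $s=0$ and $s=1$ are $\bb L$ and $g^*\bb L$.

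Finally, $\widetilde{\bb L}$ descends to the product of $X$ with a rigid disc at some finite level. By relative GAGA it is algebraic over the spectrum of the Tate algebra. Since $X$ is proper, the K\"unneth formula for $\pi_1$ \cite[X, Cor.~1.7]{SGA} shows that all its fibres are isomorphic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ram}]
We first treat projective curves. By \cite[Cor.~3.3.6]{Wi}, the ramification filtration of $G_K$ induces that of $G_F$, up to a homeomorphic reindexing of $[0,\infty)$. So there is $w_0=w_0(K,n)$ with $G_K^{w_0}\cap G_F\subseteq G_F^{3ne}$. Let $H\subseteq G_K^{w_0}$ be the closed normal subgroup of $G_K$ generated by $G_K^{w_0}\cap G_F$. By Proposition \ref{prop:disc}, $H$ fixes every isomorphism class of rank $n$. We show that $H$ contains some $G_K^w$.

Let $\widehat K=K_\infty(\mu_{p^\infty})$. The group $\Gamma=\Gal(\widehat K/K)$ is open in $\bb Z_p(1)\rtimes\bb Z_p^\times$, and its ramification subgroups are open by Sen's theorem \cite{Sen}. So the image of $G_K^{w_0}\cap G_F$ is an open subgroup of $\bb Z_p^\times$. Taking commutators, we see that the image of $H$ is open in $\Gamma$. It therefore contains $\Gamma^w$ for some $w\ge w_0$. Then
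\[G_K^w\subseteq H\cdot(G_K^{w_0}\cap G_{\widehat K})=H,\]
and $w$ was chosen independently of the curve.

If $d>1$, Bertini's theorem on $Y$ gives a complete intersection curve in $\fX$ which is smooth over $\roi_K$. The fundamental group of its geometric generic fibre surjects onto $\pi_1(X)$, so the same $w$ works.

Finally, let $d=1$ and let $U$ come from the complement of a finite \'etale divisor $Z$. Let $m$ be the order of the image of $\rho$. Choose a section $Z_0$ disjoint from $Z$, and let $\zeta$ be the canonical section of $\roi(Z+Z_0)$. For a line bundle $\mathcal L$ of large degree on $\fX$, consider the curve
\[\fX'=\{b_0x_0^m+\zeta b_1=0\}\subseteq\fX\times\bb P^1,\]
where $x_0$ is a homogeneous coordinate, and $b_0\in H^0(\mathcal L(Z+Z_0))$ and $b_1\in H^0(\mathcal L\boxtimes\roi(m))$ have general reductions. It is smooth over $\roi_K$: use Bertini away from $Z+Z_0$, and the equation along $Z+Z_0$. Its fibres are ample divisors, hence connected.

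The cover $X'\to X$ has degree $m$ and is totally ramified over $Z+Z_0$. Because of the ramification over $Z$, the pullbacks of $\rho$ and of its conjugates extend to $X'$. So $\rho$ and $g^*\rho$ become isomorphic on $X'$ for $g\in G_K^w$. Because of the ramification over $Z_0$, the cover is linearly disjoint from every \'etale Galois cover of $U$. Hence $\pi_1(X'\times_XU)\to\pi_1(U)$ is surjective, and $\rho\cong g^*\rho$.
\end{proof}

\section{Some examples}
The first example shows that semistability in Theorem \ref{thm:main} has to take the connection into account. It also shows that $n-1$ cannot be lowered in Theorem \ref{thm:height} when $n\le p$.

\begin{example}
Let $\fX$ be a component of a Shimura curve for an indefinite quaternion division algebra over $\bb Q$ split at $p$, of neat level prime to $p$. The first cohomology of the universal abelian surface has a direct summand of rank two. Modulo $p$, its \'etale realisation is a representation $\rho$, and its prismatic realisation is a lattice $M\subseteq\cM_\rho$. The exponents of $(\phi^*M,M)$ are $0$ and $e$.

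The Gauss--Manin connection $\cE(M)$ has a Hodge subbundle of positive degree, and its Kodaira--Spencer map is an isomorphism. So for $2\le n\le p$, the connection $\mathrm{Sym}^{n-1}\cE(M)$ is an oper. It is stable as a connection and unstable as a bundle. By Lemmas \ref{lem:compare} and \ref{lem:eta}, every semistable lattice for $\mathrm{Sym}^{n-1}\rho$ is a multiple of $\mathrm{Sym}^{n-1}M$. The exponents of Frobenius on this lattice are $0,e,\dots,(n-1)e$.
\end{example}

The number $w$ in Theorem \ref{thm:ram} must depend on the rank.

\begin{example}
Let $e=1$, and let $\fX$ be the canonical lift of an ordinary elliptic curve, with Tate module $T=\bb Z_p(1)\oplus\bb Z_p$. For $m\ge2$, divide $T/p^m$ by the subgroup generated by $(\zeta_{p^m},1)$, where $\zeta_{p^m}$ is a primitive $p^m$-th root of unity. The quotient is cyclic of order $p^m$, and it acts faithfully through a unipotent Jordan block of size $n=p^{m-1}+1$. An element of $G_K$ which fixes the class of this representation preserves its kernel, and so fixes $\zeta_{p^m}$. Hence $w(K,n)>m-1=\log_p(n-1)$.
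\end{example}

\end{document}
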